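# Vertex-Reinforced Random Walks on $\mathbb Z^d$: Subpolynomial Range above the Square Root

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vertex-reinforced random walk on $\mathbb Z^d$ jumps to a neighbour with probability proportional to $w(k)$, where $k$ is the number of earlier visits to that neighbour. Let $w(k)$ be asymptotic to a multiple of $k^\alpha$, with $1/2<\alpha<1$. Under a mild regularity assumption we prove that, almost surely, the walk visits only $n^{o(1)}$ sites in $n$ steps. This holds in every dimension, however weak the reinforcement. The exponent $1/2$ is sharp: for $\alpha<1/2$ the range grows at least like a power of $n$.

**Contents.** 1. Introduction. 2. Hypotheses and main results. 3. Local clocks. 4. Trapping near the maximum of a Lyapunov function. 5. The geometry of peaks. 6. Subpolynomial growth of the range. 7. Appendix.

## 1 Introduction

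Let $w:\mathbb N\to(0,\infty)$ be a nondecreasing function, called the *weight*. The *vertex-reinforced random walk* on $\mathbb Z^d$ with weight $w$ is the process defined by $X_0=0$ and
$$
\mathsf P[X_{n+1}=y\mid\mathcal F_n]=\frac{w(Z_n(y))}{\sum_{z\sim X_n}w(Z_n(z))},\qquad y\sim X_n. \tag{1}
$$
Here $Z_n(y)$ is the number of visits to $y$ up to time $n$, and $\mathcal F_n=\sigma(X_0,\dots,X_n)$. The *range* is $R_n=\{X_0,\dots,X_n\}$. A constant weight gives simple random walk.

The model is due to Pemantle (1992). For weights of order $k^\alpha$ the following is known.

- If $\alpha>1$, the range is finite on every graph of bounded degree (Benaïm, Raimond and Schapira (2013)).
- For the linear weight, the walk on $\mathbb Z$ ends up on five sites (Pemantle and Volkov (1999), Tarrès (2004)). On $\mathbb Z^d$, Volkov (2001) showed that the range is finite with positive probability.
- If $\alpha<1$, Volkov (2006) proved that the range on $\mathbb Z$ is infinite. Recurrence on $\mathbb Z$ was obtained by Chen and Kozma (2014) and Singh (2014) for $\alpha<1/2$, and by Qin (2026) for all $\alpha<1$.

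The results for $\alpha<1$ rely on the order of the line. We know of no published estimate on the growth of the range for $\alpha<1$ and $d\ge2$. Koo and Ju (2026), who measure the growth exponent of the range numerically on trees, describe even the planar case as entirely open. Two basic questions are the following.

**(a)** Does the walk spread at a polynomial rate when the dimension is large and the reinforcement is weak, for instance when $w(k)=1+\delta k^\alpha$ with $\delta$ small?

**(b)** At which value of $\alpha$ does the answer change?

Related models suggest a positive answer to (a). Weak linear edge reinforcement is transient for $d\ge3$ (Disertori, Sabot and Tarrès (2015)), and so is weak once-reinforcement in high dimensions (Elboim and Kozma (2026)). Vertex reinforcement behaves differently:

> *In every dimension and for every strength of reinforcement, the growth exponent of the range is almost surely zero if $1/2<\alpha<1$, and is bounded away from zero if $\alpha<1/2$.*

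The difficulty is to obtain probability one. The usual method, from Pemantle and Volkov (1999) and Volkov (2001), gives the walk a fresh chance of being trapped whenever it reaches new territory. On a lattice, the walk might always reach new territory next to heavily reinforced sites that pull it back. Most of the proof consists in excluding this.

Section 2 contains the statements and Section 3 the martingale estimates. Section 4 constructs a trap. Section 5 shows that there are many chances to enter one, and Section 6 concludes. The case $\alpha<1/2$ is treated in the appendix.

## 2 Hypotheses and main results

Except in Proposition 2.5 and its proof, we work under the following hypothesis.

**Hypothesis 2.1 (Standing assumption).** *The weight $w$ is positive and nondecreasing, its increments are bounded, and*
$$w(k)=c_w\,k^\alpha\,\big(1+O(k^{-\delta_w})\big)$$
*for some $\alpha\in(1/2,1)$ and $c_w,\delta_w>0$.*

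Multiplying $w$ by a constant does not change (1), so we take $c_w=1$.

**Example 2.2.** The weights $(1+\delta k)^\alpha$ and $1+\delta k^\alpha$ satisfy the hypothesis for every $\delta>0$.

**Notation.** We write $|x|$ for the $\ell^1$ norm, $B(x,r)$ for the corresponding closed ball of $\mathbb Z^d$, and $Af(x)=\sum_{y\sim x}f(y)$. The letters $c,C$ denote positive constants that may change from line to line. They depend on $d$, on $w$, and on the further parameters indicated in each section.

For $a\in\{0,1\}^{\mathbb Z^d}$, let $\mathsf P_a$ be the law of (1) when
$$Z_n(x)=a(x)+\#\{0\le k\le n:X_k=x\}.$$
Thus $\mathsf P=\mathsf P_0$. No constant depends on $a$.

### 2.1 The range theorem

**Theorem 2.3.** *Let $d\ge1$. For every $\varepsilon>0$ there is $c>0$ such that, for all large $n$,*
$$\mathsf P\big[|R_n|\ge n^\varepsilon\big]\le \exp(-n^c).$$

The proof is completed in Section 6. Since $\max_{k\le n}|X_k|\le|R_n|\le n+1$, it has the following consequence.

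**Corollary 2.4.** *Almost surely $|R_n|=n^{o(1)}$ and $\max_xZ_n(x)=n^{1-o(1)}$. Moreover, $\mathsf E[\max_{k\le n}|X_k|^p]=n^{o(1)}$ for every $p>0$.*

The next statement shows that $1/2$ is the threshold. It is much easier, and is proved in Section 7.

**Proposition 2.5.** *Let $w$ be positive and nondecreasing, with $w(k)=O(k^\alpha)$ for some $0\le\alpha<1/2$. Then almost surely*
$$\liminf_{n\to\infty}\frac{\log|R_n|}{\log n}\ge\frac{1-2\alpha}{3-2\alpha}.$$

### 2.2 Confinement

The trap used in the proof of Theorem 2.3 is provided by the following result, also proved in Section 6.

**Theorem 2.6.** *There is $p>0$ such that, for every $\varepsilon>0$, all $n\ge n(\varepsilon)$ and all $a$,*
$$\mathsf P_a\big[R_n\subset B(0,\varepsilon\log n)\big]\ge p.$$

**Remark 2.7.** These results determine the growth exponent for $\alpha>1/2$. We do not prove recurrence, we do not identify the exact order of $|R_n|$, and we do not treat $\alpha=1/2$.

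## 3 Local clocks

Set $q=\alpha/(1-\alpha)>1$ and
$$u_k=w(Z_k),\qquad \pi_k=u_k\,Au_k,\qquad v_k(x)=1+(1-\alpha)\sum_{j<Z_k(x)}\frac1{w(j)}.$$
Then $u\asymp v^q$ and $1+Z\asymp v^{q+1}$. More precisely,
$$u=v^q\,(1+O(v^{-c})),\qquad Z=v^{q+1}\,(1+O(v^{-c})). \tag{2}$$

Step $k$ of the walk is a step on the network with conductances $u_k(x)u_k(y)$. Let $r_k(x,y)$ be the least resistance of a path from $x$ to $y$ in this network. It is nonincreasing in $k$.

Define the *local clock* $\tau$ and its weighted version $\ell$ by
$$\tau_{ij}(x)=(1-\alpha)\sum_{i\le k<j}\frac{\mathbf 1_{\{X_k=x\}}}{\pi_k(x)},\qquad \ell_j(x)=\sum_{k<j}u_k(x)\,\tau_{k,k+1}(x).$$

Since $Z_k\le2+AZ_k$, we have $Au_k\ge cu_k$. Summing over the successive values of $Z(x)$ gives
$$\ell_j(x)\le Cv_j(x),\qquad \tau_{i\infty}(x)\le C\Big(\max_{B(x,1)}v_i\Big)^{1-q}. \tag{3}$$
For the second bound, call the maximum $V$. A visit to $x$ from time $i$ on, made with count $Z$, contributes at most $CZ^{-\alpha}/\max(Z^\alpha,V^q)$. The sum over $Z\ge1$ is $O(V^{1-q})$ because $2\alpha>1$.

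### 3.1 Electrical networks

We recall three classical facts (see Lyons and Peres (2016), Chapters 2–4). Let $h$ be the voltage of a current flowing from $x$ to $y$ in a finite connected network, with $h(y)=0$.

**(E1)** One has $0\le h\le h(x)$. For a unit current, $h(x)$ is at most the resistance of any path from $x$ to $y$.

**(E2)** No edge carries more than the total current.

**(E3)** Normalize either the current or $h(x)$ to be $1$. By Kirchhoff's formulas, each $h(z)$ is a ratio of polynomials in the conductances, with nonnegative coefficients and degree at most one in each variable. Hence multiplying $k$ conductances by $b\ge1$ multiplies $h(z)$ by at most $b^k$.

### 3.2 Synchronization

The next lemma says that well-connected sites have nearly equal clocks. Voltages as supermartingales in changing networks appear in Amir, Benjamini, Gurel-Gurevich and Kozma (2020), Chen and Kozma (2014), and Park and Ray (2024). The martingale behind (5) is that of Tarrès (2004) and Basdevant, Schapira and Singh (2014).

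**Lemma 3.1.** *Let $n\ge2$, $i_0\le n$ and $\lambda\ge1$, and set $\Lambda_j=\lambda+|R_j|\log n$. Given $\mathcal F_{i_0}$, the following holds with probability at least $1-Cn^Ce^{-\lambda}$. For all $i_0\le i\le j\le n$, all sites $x,y$ and all $\theta\in(0,1]$,*
$$|\tau_{ij}(x)-\tau_{ij}(y)|\le\theta\min\{\tau_{ij}(x),\tau_{ij}(y)\}+C\theta^{-1}\Lambda_j\,r_i(x,y), \tag{4}$$
$$|v_j(x)-v_i(x)-A(\ell_j-\ell_i)(x)|\le C\lambda. \tag{5}$$

**Proof:** Fix $i$, $\theta$ and $x\ne y$. Condition on $\mathcal F_i$ and put $r=r_i(x,y)$. Work in a ball containing $B(0,n+1)$ and an optimal path from $x$ to $y$.

For $k\ge i$, let $h_k$ be the voltage of the unit current from $x$ to $y$ at time $k$. Set $f_k=1+\theta h_k/r$. By (E1), $1\le f_k\le1+\theta$. Also
$$\mathsf E[f_k(X_{k+1})\mid\mathcal F_k]=f_k(X_k)-\frac\theta r\,\frac{\mathbf 1_{\{X_k=x\}}-\mathbf 1_{\{X_k=y\}}}{\pi_k(X_k)}.$$
By (E3), $f_{k+1}\le b_k^{2d}f_k$, where $b_k=u_{k+1}(X_{k+1})/u_k(X_{k+1})$. Therefore
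$$f_j(X_j)\prod_{i\le k<j}b_k^{-2d}\;\exp\Big[\frac{\theta}{(1-\alpha)r}\Big(\frac{\tau_{ij}(x)}{1+\theta}-\tau_{ij}(y)\Big)\Big],\qquad i\le j\le n,$$
is a positive supermartingale whose initial value is at most $2$. It stays below $e^\lambda$ with probability at least $1-2e^{-\lambda}$. Since $\prod b_k\le(Cn)^{|R_j|}$, we then have
$$\tau_{ij}(x)\le(1+\theta)\tau_{ij}(y)+C\Lambda_jr/\theta.$$
Exchanging $x$ and $y$ gives (4).

Only polynomially many choices of $(i,\theta,x,y)$ need be considered. Indeed, clocks vanish outside $B(0,n)$, so by shortening paths we may take $x,y\in B(0,n+1)$. We may take $\theta$ dyadic. Finally, (4) is trivial for $\theta\le2/n$, because $\tau_{ij}(x)\le n/\pi_i(x)\le nr$.

For (5), put $\xi_k=\mathbf 1_{\{X_{k+1}=x\}}/u_k(x)$. The quantity to be bounded is
$$(1-\alpha)\sum_{i\le k<j}\big(\xi_k-\mathsf E[\xi_k\mid\mathcal F_k]\big).$$
For $t=\pm w(0)/2$, the product $\prod(1+t\xi_k)\exp(-t\mathsf E[\xi_k\mid\mathcal F_k])$ is a positive supermartingale. Moreover $\log(1+t\xi_k)\ge t\xi_k-t^2\xi_k^2$, and $\sum\xi_k^2\le\sum_jw(j)^{-2}<\infty$. The maximal inequality and a union bound finish the proof. **QED**

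### 3.3 The equation $\dot v=Av^q$

Fix a reference site $z$ and times $i<j$. Let $\tilde v_\sigma$, for $0\le\sigma\le\tau_{ij}(z)$, be the continuous piecewise linear function with $\tilde v_0=v_i$ and slope $Au_k$ on $(\tau_{ik}(z),\tau_{i,k+1}(z))$. Set
$$e_{ij}(y)=\max_{i\le l\le j}\Big|\sum_{i\le k<l}u_k(y)\big(\tau_{k,k+1}(y)-\tau_{k,k+1}(z)\big)\Big|.$$
If (5) holds, then for $i\le k\le j$ and $\tau_{ik}(z)\le\sigma\le\tau_{i,k+1}(z)$,
$$|\tilde v_\sigma-v_k|\le C\lambda+Ae_{ij}+\frac{Au_j}{\pi_i(z)}. \tag{6}$$

The error $e_{ij}$ is subadditive over adjacent time intervals. Summation by parts, using that $u_k(y)$ is nondecreasing, gives
$$e_{ij}(y)\le u_j(y)\max_{i\le k\le l\le j}|\tau_{kl}(y)-\tau_{kl}(z)|. \tag{7}$$
From (3) we also have
$$e_{ij}(y)\le Cv_j(y)+u_j(y)\,\tau_{ij}(z). \tag{8}$$
Where these errors are small, (2) and (6) show that $\tilde v$ approximately solves $\dot v=Av^q$.

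## 4 Trapping near the maximum of a Lyapunov function

In this section we establish a first form of confinement.

**Proposition 4.1.** *Let $\zeta=(2\alpha-1)/4$. There are $p_0>0$ and $k_0$ such that, with $\mathsf P_a$-probability at least $p_0$, for all $k\ge k_0$,*
$$R_k\subset B(0,C\log k)\qquad\text{and}\qquad\max\{Z_k(X_k),Z_k(X_{k+1})\}\ge ck^\zeta.$$

### 4.1 The function $H$

For a nonzero, finitely supported $p\ge0$, set
$$H(p)=\frac{\sum_xp(x)^\alpha\,Ap^\alpha(x)}{\big(\sum_xp(x)\big)^{2\alpha}},\qquad H^*=\sup H.$$
On finite graphs this is the Lyapunov function of Pemantle (1992), Benaïm (1997), and Benaïm, Raimond and Schapira (2013). Its monotonicity comes from the symmetry of $A$.

For a probability vector $p$, the inequality $p(x)^{1-\alpha}p(y)^\alpha\le(1-\alpha)p(x)+\alpha p(y)$ gives
$$\sum_{x:\,p(x)\le t}p(x)^\alpha Ap^\alpha(x)\le2d\,t^{2\alpha-1}. \tag{9}$$
Hence $H^*<\infty$. Also, $H(p)\ge H^*/2$ implies $\max p\ge c_1$, where $c_1=c_1(d,\alpha)>0$.

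**Lemma 4.2.** *For every $\varepsilon_0\in(0,1)$ there is $\varepsilon_1\in(0,H^*/2)$ with the following property. If a probability vector satisfies $H(p)\ge H^*-\varepsilon_1$, then $\{p\ge\varepsilon_0\}$ lies in a single connected component of $\{p\ge\varepsilon_1\}$.*

**Proof:** Take $\varepsilon_1<\varepsilon_0$. If the conclusion fails, every component has mass at most $1-\varepsilon_0$. By (9),
$$H(p)\le H^*(1-\varepsilon_0)^{2\alpha-1}+4d\,\varepsilon_1^{2\alpha-1}.$$
This is less than $H^*-\varepsilon_1$ when $\varepsilon_1$ is small. **QED**

### 4.2 The initial path

Fix $\varepsilon_0\le c_1/3$, sufficiently small in terms of $d$ and $w$, and let $\varepsilon_1$ be given by Lemma 4.2. Choose a ball $B_0$ centred at $0$ such that the maximum of $H$ over probability vectors on $B_0$ exceeds $H^*-\varepsilon_1/4$. Let $p^*$ be a maximizer.

The vector $p^*$ is positive on $B_0$, since moving mass $t$ to an empty neighbour of its support would gain order $t^\alpha$. Lagrange's condition reads
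$$(p^*)^\alpha A(p^*)^\alpha=H(p^*)\,p^*.$$
This has two consequences.

First, for small $\varepsilon_0$, every $x\in B_0$ with $p^*(x)\le2\varepsilon_0$ has a neighbour of mass at least $5p^*(x)$.

Second, there are closed paths from $0$ in $B_0$ whose visit frequencies are arbitrarily close to $p^*$. It suffices to cross each edge $xy$, in both directions, a number of times nearly proportional to $p^*(x)^\alpha p^*(y)^\alpha$.

Let $\mu_k=(Z_k-a)/(k+1)$ be the occupation measure. For a large integer $M_0$, set
$$M_j=2^jM_0,\qquad n_j=\inf\{k:\max Z_k=M_j\},\qquad z_j=X_{n_j}.$$
*Stage $j$* is the time interval $[n_j,n_{j+1})$.

We condition on the event that the walk repeats a suitable closed path until time $n_0$. For fixed $M_0$, this event has probability bounded below uniformly in $a$. We can arrange that $H(\mu_{n_0})\ge H^*-\varepsilon_1/2$, and that every $x\in B_0$ satisfies
$$\mu_{n_0}(x)\ge\varepsilon_0\qquad\text{or}\qquad\max_{y\sim x}Z_{n_0}(y)\ge4Z_{n_0}(x). \tag{10}$$
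In the rest of this section, constants may depend on $\varepsilon_0,\varepsilon_1,B_0$, but not on $M_0$. Those written $c_0,C_0$ depend only on $d$ and $w$.

At a time $k$ of stage $j$, call a site $x$ *heavy* if $Z_k(x)>M_j^\zeta$. Call an edge *light* if neither endpoint is heavy. Consider the following properties of a time $k\ge n_0$.

**(P1)** $H(\mu_k)\ge H^*-\varepsilon_1$.

**(P2)** Every heavy site $x$ satisfies at least one of the following:

- (i) $Z_k(y)\ge2Z_k(x)$ for some $y\sim x$;
- (ii) $\mu_i(x)\ge\varepsilon_0$ and $Z_k(x)\le4i$ for some $i\in[n_0,k]$.

**(P3)** If $k>n_0$, the edge $X_{k-1}X_k$ was not light at time $k-1$.

**(P4)** Inequalities (4) and (5) hold with $i_0=n_0$, $n=k$ and $\lambda=(\log k)^2$.

All four hold at time $n_0$. Let $S$ be the first time at which one of them fails. It is a stopping time.

**Lemma 4.3.** *Let $k<S$ belong to stage $j$. Then $M_j-2\le k<C_0M_j$, and every heavy site $x$ satisfies*
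$$r_k(x,z_j)\le Cu_k(x)^{-2},\qquad|x|\le C\log k. \tag{11}$$

**Proof:** The bounds on $k$ follow from $M_j\le\max Z_k<2M_j$ and $\max\mu_k\ge c_1$.

Starting from $x$, follow neighbours as in (i) until a site $x'$ of type (ii) is reached. Let $i$ be the corresponding time. This path has length at most $C\log k$ and resistance at most $Cu_k(x)^{-2}$.

Let $l$ be the stage of $i$. For $n_l\le i'\le\min(n_{l+1},k)$ we have $\mu_{i'}(z_l)\ge c_1/3\ge\varepsilon_0$. By Lemma 4.2, $x'$ is joined to $z_l$ by at most $1/\varepsilon_1$ sites, each visited at least $\varepsilon_1i$ times. In the same way $z_l$ is joined to $z_{l+1}$ at time $n_{l+1}$, and so on up to $z_j$. The total resistance of these paths is at most $Ci^{-2\alpha}\le Cu_k(x)^{-2}$.

Finally $z_0\in B_0$ and $|z_{l+1}-z_l|\le1/\varepsilon_1$ for all $l<j$, which gives the bound on $|x|$. **QED**

In particular, if $k\le S$ and (P3) holds at time $k$, then $R_k\subset B(0,C\log k)$. In that case $\Lambda_k\le C(\log k)^C$ in (P4).

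### 4.3 A deterministic lemma

**Lemma 4.4.** *If $M_0$ is large and $S<\infty$, then (P3) or (P4) fails at time $S$.*

**Proof:** Suppose that (P3) and (P4) hold at $k=S$. We prove (P1) and (P2) at time $k$.

*Step 1: (P1).* Let $n_j<k\le n_{j+1}$, $z=z_j$ and $V=M_j^{1-\alpha}$. Then $v_k\le CV$, and $\tau_{n_jk}(z)\le CV^{1-q}$ by (3).

We claim that $e_{n_jk}(y)\le CV^{1-c}$ for every $y$. Until $v(y)$ reaches $V^{3/4}$, this follows from (8). From then on $y$ is heavy, and $r(y,z)\le CV^{-3q/2}$ by (11). The claim then follows from (7) and (4), with $\theta$ a small negative power of $V$.

Let $f_\sigma$ equal $\tilde v_\sigma$ on a ball of radius $C\log k$ containing $R_k$, and $0$ elsewhere. By (2) and (6), on this ball
$$\dot f=Af^q+O(V^{q-c}).$$
Put $N=\sum f^{q+1}$ and $F=\sum f^qAf^q$. Then $N\ge cV^{q+1}$ and $H(f^{q+1})=FN^{-2\alpha}$. Using the symmetry of $A$, and absorbing logarithms by decreasing $c$, we get
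$$\frac d{d\sigma}H(f^{q+1})=2qN^{-2\alpha}\Big(\sum f^{q-1}(Af^q)^2-\frac{F^2}N\Big)+O(V^{q-1-c}).$$
The bracket is nonnegative by the Cauchy–Schwarz inequality. The $\sigma$-interval has length at most $CV^{1-q}$. At its two ends, $f^{q+1}$ differs from $Z_{n_j}-a$ and from $Z_k-a$, respectively, by $O(V^{q+1-c})$ at each site of the ball. Hence
$$H(\mu_k)\ge H(\mu_{n_j})-CM_j^{-c}.$$
The same estimate holds for each earlier stage. For large $M_0$ the total loss is less than $\varepsilon_1/2$.

*Step 2: (P2).* Let $x$ be heavy at time $k$, and put $Z=Z_k(x)$, so that $Z\ge ck^\zeta$. If $Z_{n_0}(x)\ge Z/2$, then (10) gives (i) or (ii).

Otherwise, let $i+1\in(n_0,k]$ be the first time at which the count of $x$ reaches $Z/2$. If $\mu_{i+1}(x)\ge\varepsilon_0$, then (ii) holds. So suppose that $\mu_{i+1}(x)<\varepsilon_0$. Then $Z\le C_0\varepsilon_0M_l$, where $l$ is the stage of $i$.

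By (P3), whichever of $X_i$ and $X_{i+1}=x$ has the larger count at time $i$ is heavy. Thus (11) gives $r_i(x,z_l)\le CZ^{-2\alpha}$. By (3) and (4),
$$\tau_{ik}(x)\le C_0M_l^{1-2\alpha}+C(\log k)^CZ^{-2\alpha}\le\big(C_0\varepsilon_0^{2\alpha-1}+o(1)\big)Z^{1-2\alpha},$$
where $o(1)$ refers to $M_0\to\infty$.

If (i) failed, each of the at least $Z/2-2$ visits to $x$ in $[i,k)$ would add at least $c_0Z^{-2\alpha}$ to its clock. This contradicts the last bound when $\varepsilon_0$ is small. **QED**

### 4.4 Proof of Proposition 4.1

We estimate the probability that $S$ is caused by the crossing of a light edge during stage $j$. Write $M=M_j$, $z=z_j$ and $b=M^\zeta$. All times $k$ below satisfy $n_j\le k<\min(n_{j+1},S)$. Their number is at most $C_0M$.

Let $g_k(x)$ be the probability that the Markov chain with frozen weights $u_k$, started at $x$, crosses a light edge before hitting $z$. Thus $g_k(z)=0$.

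To view $g_k$ as a voltage, replace each light edge by two edges of the same conductance, joining its endpoints to a new vertex held at voltage $1$. Only the sites connected to $z$ by edges that are not light matter, since $g_k=1$ elsewhere. These sites lie in $B(0,C\log M)$. The total current is therefore at most
$$J=C(\log M)^d\,b^{2\alpha}.$$
By (E2), $|g_k(x)-g_k(y)|\le J/(u_k(x)u_k(y))$ on every edge that is not light. On light edges this inequality is trivial. Hence
$$g_k(x)\le\min\{1,\;Jr_k(x,z)\}. \tag{12}$$

Let $I_k$ be the indicator that step $k$ crosses a light edge. Then
$$\mathsf E[I_k+(1-I_k)g_k(X_{k+1})\mid\mathcal F_k]\le g_k(X_k)+J\,\frac{\mathbf 1_{\{X_k=z\}}}{\pi_k(z)}.$$
Within a stage the set of light edges can only shrink, which decreases $g$. By (E3) and the boundedness of the increments of $w$,
$$g_{k+1}\le\big(1+C/u_k(X_{k+1})\big)\,g_k.$$
When $X_k=y$, updating $g$ therefore costs at most
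$$\frac C{Au_k(y)}\sum_{x\sim y}g_k(x) \tag{13}$$
in conditional expectation.

If $y$ is heavy, (11) and (12) give $g_k(x)\le C\min\{1,J/u_k(y)\}$ for $x\sim y$. So (13) is at most $C\min\{u_k(y),J\}/\pi_k(y)$.

If $y$ is not heavy, then $k>n_j$, and $y'=X_{k-1}$ was heavy at time $k-1$. In this case (13) is at most $C/u_{k-1}(y')$. The probability of stepping from $y'$ to a site that is not heavy is at most $Cb^\alpha/Au_{k-1}(y')$. Charged to step $k-1$, this cost is thus at most
$$Cb^\alpha/\pi_{k-1}(y')\le C\min\{u_{k-1}(y'),J\}/\pi_{k-1}(y').$$

Since $g_{n_j}(X_{n_j})=0$, summing over $k$ and using (3) yields
$$\mathsf E\sum_kI_k\le CJM^{1-2\alpha}+C\,\mathsf E\sum_{k:\,X_k\text{ heavy}}\frac{\min\{u_k(X_k),J\}}{\pi_k(X_k)}.$$

Fix a site $y$ and a dyadic number $U\ge cb^\alpha$. By (3), (4) and (11), the clock of $y$ advances by at most
$$CM^{1-2\alpha}+C(\log M)^CU^{-2}$$
while $y$ is heavy and $U\le u_k(y)<2U$. The last step, which (P4) may not cover, adds at most $CU^{-2}$. Multiply by $\min\{2U,J\}$ and sum over $U$ and $y$. We obtain
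$$\mathsf E\sum_kI_k\le C(\log M)^C\big(b^{2\alpha}M^{1-2\alpha}+b^{-\alpha}\big)\le CM^{-c}.$$

By Lemmas 3.1 and 4.4, the conditional probability that $S<\infty$ is at most
$$C\sum_jM_j^{-c}+C\sum_{k\ge n_0}k^Ce^{-(\log k)^2}.$$
This is less than $1/2$ for large $M_0$. On $\{S=\infty\}$, the two assertions of the proposition follow from Lemma 4.3 and (P3). **QED**

## 5 The geometry of peaks

This section is deterministic. Fix an integer $D\ge1$ and a number $\beta\in(1,1/\alpha)$. Constants may now depend on $D$ and $\beta$, and $o(1)$ refers to $m\to\infty$.

Let $\mathcal E_m$ be the event of Lemma 3.1 with $i_0=0$, $n=m^D$ and $\lambda=m^{(1-\alpha)/2}$. For large $m$,
$$\mathsf P_a[\mathcal E_m^c]\le\exp(-m^c). \tag{14}$$
We consider a trajectory in $\mathcal E_m$ and a time $\nu\le m^D$ with $|R_\nu|\le m$. Up to time $\nu$, inequality (4) then holds with $\Lambda_j\le Cm\log m$.

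**Proposition 5.1.** *Let $\varepsilon>0$ and let $m$ be large. For every $y\in R_\nu$ there are a time $t\le\nu$ and a set $W\supset B(y,\varepsilon\log m)$ such that:*

**(i)** *every site of $W$ is joined to $y$ by a path in $W$ of length at most $2\varepsilon\log m$;*

**(ii)** *$W\cap R_t\ne\emptyset$;*

**(iii)** *$Z_t\le m^{\beta+\varepsilon}$ at all sites within distance $2$ of $W$.*

The exponent $\beta$ is chosen for two reasons. Since $\beta>1$, clocks synchronize where the counts exceed $m^\beta$. Since $\alpha\beta<1$, counts of about $m^\beta$ give weights much smaller than $m$.

Set
$$K=m^{\beta(1-\alpha)},\qquad s=\log_q\log m,\qquad T_k=\tau_{k\nu}.$$
Note that $e^{s^2}=m^{o(1)}$, and that for $h\ge K$,
$$\lambda\le h^{1/2},\qquad(m\log m)\,h^{-2q}\le m^{-c}h^{1-q}. \tag{15}$$

For a constant $\rho>0$ chosen in Lemma 5.2, a *peak* is a pair $(z,k)$, with $k\le\nu$, such that
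$$v_k(z)\ge K\qquad\text{and}\qquad T_k(z)\ge\rho\,v_k(z)^{1-q}.$$
Its *height* is $v_k(z)$. By (3), the remaining clock at a peak is of the largest possible order.

Here is an outline of the argument.

- Every heavily visited site lies within distance about $s$ of an earlier peak (Section 5.1).
- A peak cannot be much lower than an earlier peak within distance about $2s$ (Section 5.2).
- Every high peak has a much lower predecessor close by. This follows from a localized Lyapunov function (Section 5.3).
- Going backwards in time, we use the gap between $s$ and $2s$ to build a short path that avoids all heavily visited sites (Section 5.4).

Let $N_d\ge1$ be a bound, uniform in $s\ge1$, for the number of points of a ball of radius $5s$ whose mutual distances exceed $s/2$. Put
$$\eta=\frac{e^{-4N_d}}{14N_d}.$$

### 5.1 Finding a peak

**Lemma 5.2.** *There is $\rho>0$ for which the following holds. Let $k\le\nu$, $h\ge Ke^{s^2}$ and $e\le Q\le m^D$. Suppose that*
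$$v_k(x)\ge h\qquad\text{and}\qquad v_k(y)\le Qh\ \text{ for all }y\sim x. \tag{16}$$
*Then there is a peak $(z,i)$ with $i<k$, height at least $he^{-Cs}$, and*
$$|z-x|\le(1+\eta/2)\log_q\log Q+C.$$

**Proof:** Choose $\delta>0$ such that $\log\frac q{1+\delta}\ge\frac{\log q}{1+\eta/2}$.

By (5), some neighbour $x'$ of $x$ has $\ell_k(x')\ge h/(4d)$. Split $\ell_k(x')$ according to the dyadic interval $[h',2h')$ containing $v(x')$ at the time of each visit. By (3), the levels $h'<ch$ contribute at most $h/(8d)$. The sum of $(h/h')^\delta$ over the other levels is bounded. Hence some level $h'\in[ch,Qh]$ contributes at least
$$ch\,(h/h')^\delta\ge\theta h',\qquad\text{where }\theta=cQ^{-(1+\delta)}.$$

Let $k'<k$ be the first time at which $v(x')\ge h'$. At most $Ch'^{\,q+1}$ visits occur at this level. For any $y\sim x'$, each of them adds at most $1/u_{k'}(y)$ to $\ell(x')$. Therefore $v_{k'}(y)\le C\theta^{-1/q}h'$. So (16) holds for $(x',k',h')$ with
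$$Q'=CQ^{(1+\delta)/q}.$$
In addition, $T_{k'}(x')\ge c\,\theta\,h'^{\,1-q}$.

Repeat this step $\lceil(1+\eta/2)\log_q\log Q\rceil$ times. The parameter $Q$ is then bounded by a constant, so one further step has $\theta$ bounded below. Throughout, the levels stay above $he^{-Cs}\ge K$. The last step yields the required peak and fixes $\rho$. **QED**

### 5.2 Comparing two peaks

**Lemma 5.3.** *Let $(z,k)$ be a peak of height $h$.*

**(i)** *One has $v_k\ge h\,m^{-o(1)}$ on $B(z,(1-\eta/4)s)$.*

**(ii)** *If $(z',k')$ is a peak with $k'\le k$ and $|z-z'|\le(2-\eta)s$, then its height is at most $Ch$.*

**Proof:** (i) By (3), $v_k\le Ch$ on the neighbours of $z$. So, while $v(z)$ rose from $h/2$ to $h$, the clock of $z$ advanced by at least $ch^{1-q}$, in increments of order $h^{-2q}$. Divide this period into $\lceil s\rceil$ consecutive intervals $I_0,I_1,\dots$, in each of which that clock advances by at least $ch^{1-q}/s$.

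Define $a_0=1/2$ and $a_{l+1}=ca_l^q/s$. For $l\le(1-\eta/4)s$,
$$\log(1/a_l)\le Cq^l\log s=o(\log m).$$
We show by induction on such $l$ that $v\ge a_lh$ on $B(z,l)$ at the start of $I_l$.

If this holds for $l$, then $r(y,z)\le Cs(a_lh)^{-2q}$ for $y\in B(z,l)$. By (4) and (15), the clock of $y$ advances by at least $ch^{1-q}/s$ during $I_l$. Thus $\ell(y)$ increases by at least $ca_l^qh/s$. By (5), every neighbour of $y$ then has $v\ge a_{l+1}h$.

(ii) Let $h'$ be the height of $(z',k')$. We may assume $h'\ge h$. Applying (i) to both peaks along a geodesic gives $r_k(z,z')\le h^{-2q}m^{o(1)}$. By (3), (4) and (15),
$$\rho h^{1-q}\le T_k(z)\le2T_k(z')+m^{-c}h^{1-q}\le Ch'^{\,1-q}+m^{-c}h^{1-q}.$$
Hence $h'\le Ch$. **QED**

### 5.3 Peaks move slowly

The next proof adapts to the lattice the weighted energy in similarity variables of Giga and Kohn (1989).

**Lemma 5.4.** *Fix $L\ge1$ and let $m$ be large. If $(z,k)$ is a peak of height $h\ge Ke^{2s^2}$, then there is a peak $(z',i)$ with $i\le k$, $|z-z'|\le\eta s$, and height at most $he^{-Ls}$.*

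**Proof:** Among the peaks located in $B(z,\eta s)$, choose $(z',i)$ with $i$ minimal. Suppose that its height $h'$ exceeds $he^{-Ls}$. The constants below do not depend on $L$ or on the parameter $\kappa$ of Step 2.

*Step 1: the equation.* Put $B=B(z,s/2)$ and $T=T_i(z)$. By Lemma 5.3(i), $v_i\ge h'm^{-o(1)}$ on $B(z,s/2+1)$. By (3), (4) and (15), $T\asymp h'^{\,1-q}$ and
$$|\tau_{ll'}(x)-\tau_{ll'}(z)|\le m^{-c}T\qquad\text{for }i\le l\le l'\le\nu,\ \ x\in B(z,s/2+1). \tag{17}$$

Let $t_*=((q-1)L+2)s$, and let $\sigma(t)=T(1-e^{-t})$ for $0\le t\le t_*$. If $\tau_{il}(z)\le\sigma(t)$, then (17) gives $T_l\ge Te^{-t}/2$ on $B(z,s/2+1)$. By (3), on this ball
$$v_l\le C(Te^{-t})^{-1/(q-1)}.$$

Apply Section 3.3 from time $i$ until the clock of $z$ reaches $\sigma(t_*)$. By (7) and (17), the error in (6) is at most $m^{-c}h'$ on $B$. Define
$$f_t=(Te^{-t})^{1/(q-1)}\,\tilde v_{\sigma(t)}\,\mathbf 1_B.$$
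Then $0\le f\le C$, and on $B$,
$$\dot f=G+\xi,\qquad\text{where }G=Af^q-\frac f{q-1}.$$
Here $|\xi|\le C$ at sites adjacent to the complement of $B$, and $|\xi|\le m^{-c}$ at the other sites.

We also have
$$f_0\le Ce^{-s}\quad\text{on }B(z,\eta s/2). \tag{18}$$
Indeed, suppose that $v_i(x)\ge e^{-s}h'$ at a site of this ball. Lemma 5.2, with $Q=Ce^s$, would give a peak strictly before time $i$ and within distance $O(\log s)$ of $x$. This contradicts the choice of $i$.

*Step 2: the energy.* For small $\kappa\in(0,1)$, put $\varphi(x)=e^{-\kappa|x-z|}$, $\omega=s^de^{-\kappa s/2}$, and
$$N=\sum\varphi f^{q+1},\qquad E=\frac q{q^2-1}\,N-\frac12\sum\varphi f^qAf^q.$$
Since $\sum\varphi|\xi|\le C\omega$, differentiation gives
$$\dot N=N-2(q+1)E+O(\omega). \tag{19}$$

By the symmetry of $A$, and because $A(\varphi f^q)=(1+O(\kappa))\varphi Af^q$,
$$\dot E=-q\sum\varphi f^{q-1}G\,\big(G+O(\kappa)Af^q\big)+O(\omega).$$
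Completing the square, and using $f\le C$ and $2q\ge q+1$, we get
$$\dot E\le C\kappa^2\sum\varphi f^{q-1}(Af^q)^2+C\omega\le C\kappa^2N+C\omega. \tag{20}$$

Let $\Theta=N-4(q+1)E$. For small $\kappa$, (19) and (20) give $\dot\Theta\ge\Theta/2-C\omega$. Since $\Theta(t_*)\le Cs^d$, integrating backwards shows that $\Theta\le C\omega$ on $[0,t_*-s]$. On this interval we therefore have
$$N\le4(q+1)E+C\omega\qquad\text{and}\qquad\dot E\le C\kappa^2E+C\omega.$$

By (18), $E(0)\le CN(0)\le Cs^de^{-\kappa\eta s/2}$. Gronwall's lemma gives
$$N(t)\le C(1+t_*)\,s^d\exp\big(C\kappa^2t_*-\kappa\eta s/2\big),\qquad t\le t_*-s.$$
Choose $\kappa$ small in terms of $L$. The right-hand side then tends to $0$.

*Step 3: the contradiction.* Take $t=\log(T/T_k(z))$, so that $\sigma(t)=\tau_{ik}(z)$. Since $T_k(z)\ge\rho h^{1-q}$ and $h<h'e^{Ls}$,
$$t\le(q-1)Ls+C\le t_*-s.$$
But (6) gives
$$f_t(z)=T_k(z)^{1/(q-1)}v_k(z)+o(1)\ge\rho^{1/(q-1)}-o(1).$$
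This contradicts $N(t)\to0$. **QED**

### 5.4 Proof of Proposition 5.1

Take $L=\max\{1,10D/\varepsilon\}$. Call a peak *tall* if its height is at least $Ke^{2s^2}$.

We construct a growing family $\mathcal A$ of sites, called *members*, some of which are *marked*. We also keep a current time $t$. Initially $\mathcal A=B(y,\varepsilon\log m)$, no member is marked, and $t=\nu$. Each later member comes with a peak at that site, and with a parent in $\mathcal A$. Marked members will be at mutual distances greater than $s/2$.

Define
$$g(x)=\frac1{2N_d}\exp\Big[-\sum_{z\text{ marked}}\Big(4-\frac{|x-z|}s\Big)_+\Big],$$
$$\Gamma=\{x:\operatorname{dist}(x,\mathcal A)\le(1-g(x))s\}.$$
By the definitions of $N_d$ and $\eta$,
$$7\eta\le g\le\tfrac12,\qquad|g(x)-g(x')|\le|x-x'|/s. \tag{21}$$
The set $\Gamma$ increases when a member is added.

*The construction.* If there is no tall peak strictly before time $t$ within distance $(1+\eta)s$ of $\Gamma$, stop. Otherwise choose such a peak $(z,k)$, and let $(z',i)$ be given by Lemma 5.4. Add $z'$ to $\mathcal A$ and set $t=i$. The time $t$ strictly decreases, so the construction ends.

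We now choose a parent $z''$ for $z'$ with two properties:

- $|z-z''|\le(2-\eta)s$;
- $z''$ is joined to $z'$ by a path of length at most $3s$ in the new set $\Gamma$.

*Case 1: $z'$ is within distance $s/2$ of an earlier member.* Take that member as $z''$, and leave $z'$ unmarked. The first property is clear, and a geodesic gives the second.

*Case 2: there is no such member.* Mark $z'$. In this case $g$ and $\Gamma$ denote the objects before the addition. Choose $x\in\Gamma$ with $|x-z|\le(1+\eta)s$, and put $\gamma=g(x)$. Choose an earlier member $z''$ with $|x-z''|\le(1-\gamma)s$. The first property follows from $\gamma\ge7\eta$.

Join $z''$ to $x$, and $x$ to $z'$, by geodesics. Their total length is at most $3s$. By (21), the first geodesic lies in $\Gamma$.

Let $x'$ lie on the second geodesic, at distance $bs$ from $x$. Its distance to the enlarged family is at most
$$s\,\min\{1-\gamma+b,\ 1+2\eta-b\}.$$
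Since $|x'-z'|\le2s$, marking $z'$ multiplies $g(x')$ by at most $e^{-2}<1/7$. The new value of $g(x')$ is thus at most $(\gamma+b)/7$. Now
$$\max\{\gamma-b,\ b-2\eta\}\ge(\gamma+b)/7.$$
Indeed, the first term suffices when $b\le\gamma/2$. The second suffices when $b\ge\gamma/2$, because $\gamma\ge7\eta$. Hence $x'$ belongs to the new set $\Gamma$.

*Length of the paths.* Suppose that the parent $z''$ is not an initial member. Its peak then occurs after time $k$. By Lemmas 5.3(ii) and 5.4, the height attached to $z'$ is at most $Ce^{-Ls}\le e^{-Ls/2}$ times the height attached to $z''$.

Heights lie between $1$ and $Cm^D$. So there are at most $1+3D\log m/(Ls)$ generations. Every member is therefore joined to $B(y,\varepsilon\log m)$ by a path in $\Gamma$ of length at most
$$3s+\frac{9D}L\log m\le\varepsilon\log m.$$

*Conclusion.* Let $t$ be the final time. Let $W$ be the union of $B(y,\varepsilon\log m)$ and such a path to the last member added, if any. Then (i) holds.

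If no member was added, then $t=\nu$ and $y\in W\cap R_t$. Otherwise the last member has $v_t\ge K$, so it belongs to $R_t$. This proves (ii).

Suppose finally that some site within distance $2$ of $W\subset\Gamma$ has $v_t\ge Ke^{3s^2}$. Apply Lemma 5.2 with $Q=m^D$. It gives a tall peak strictly before time $t$, within distance $(1+\eta/2)s+C\le(1+\eta)s$ of $\Gamma$. This contradicts the stopping rule. All these sites therefore satisfy
$$Z_t\le C\big(Ke^{3s^2}\big)^{q+1}=m^{\beta+o(1)},$$
which proves (iii). **QED**

## 6 Subpolynomial growth of the range

Fix $\beta\in(1,1/\alpha)$, and note that $\beta<2$. We apply Proposition 5.1 twice: first to shrink the trap, then to count the chances of entering it.

### 6.1 Proof of Theorem 2.6

Let $0<\varepsilon<2-\beta$ and $D=\lceil4/\zeta\rceil$. By (14), there is $m_0$ such that the event of Proposition 4.1 and all the events $\mathcal E_m$, $m\ge m_0$, hold together with probability at least $p=p_0/2$. We work on this intersection. Write $\operatorname{rad}(n)=\max_{k\le n}|X_k|$.

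For large $n$, set $m=\lceil n^{\zeta/4}\rceil$. Then $n\le m^D$ and $|R_n|\le C(\log n)^d\le m$. So Proposition 5.1 applies with $\nu=n$.

Given $y\in R_n$, choose $k\le t$ with $X_k\in W$. Both $Z_k(X_k)$ and $Z_k(X_{k+1})$ are at most $m^{\beta+\varepsilon}=o(n^{\zeta/2})$. Proposition 4.1 then forces $k\le\sqrt n$. Since $|y-X_k|\le2\varepsilon\log m\le\varepsilon\log n$, we obtain
$$\operatorname{rad}(n)\le\operatorname{rad}(\lfloor\sqrt n\rfloor)+\varepsilon\log n$$
for all $n\ge n_1$, where $n_1$ is deterministic and independent of $a$. Iterating gives $\operatorname{rad}(n)\le n_1+2\varepsilon\log n$. As $\varepsilon$ is arbitrary, the theorem follows. **QED**

### 6.2 Proof of Theorem 2.3

Fix an integer $D\ge1$ and a number $\gamma\in(\alpha\beta,1)$. Let $\varepsilon>0$ be small, and set
$$n=m^D,\qquad\varrho=3\varepsilon\log m+1.$$
Call a time $k$ *favourable* if
$$\mathsf P\big[\,|X_l-X_k|\le\varrho\ \text{ for all }k\le l\le k+n\ \big|\ \mathcal F_k\big]\ge m^{-\gamma}.$$
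This property depends only on $X_0,\dots,X_k$.

Suppose that $\mathcal E_m$ holds and that $|R_n|\ge m$. Let $\nu\le n$ be the first time at which the range has $m$ sites.

**Claim.** *Every $y\in R_\nu$ with $|y|>\varrho$ is within distance $\varrho$ of $X_k$ for some favourable $k\le\nu$.*

Take $W$ and $t$ from Proposition 5.1. Let $k\le t$ be the first time at which the walk is within distance $1$ of $W$. Since $|y|>\varrho$, we have $k\ge1$, and so $X_k\notin W$. At time $k$, the site $X_k$ has been visited once, and all other sites within distance $1$ of $W$ are unvisited. We now regard $W$ as a fixed set, and bound from below the probability of a continuation of $X_0,\dots,X_k$.

There is a self-avoiding path from $X_k$ to $y$ through $W$, of length at most $2\varepsilon\log m+1$. By Proposition 5.1(iii), its first step has probability at least $cm^{-\alpha(\beta+\varepsilon)}$. Each later step has probability at least $w(0)/(2d\,w(1))$.

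After the walk follows this path, all counts in $B(y,\varepsilon\log m+1)$ are $0$ or $1$. Until it leaves $B(y,\varepsilon\log m)$, the walk thus evolves as under a translate of some $\mathsf P_a$. By Theorem 2.6, applied with $\varepsilon/D$, it stays in this ball for $n$ steps with probability at least $p$.

The whole continuation has probability at least
$$cp\,m^{-\alpha(\beta+\varepsilon)-C\varepsilon}.$$
This exceeds $m^{-\gamma}$ when $\varepsilon$ is small and $m$ is large. The claim is proved.

Let $k_1$ be the first favourable time. Let $k_{i+1}$ be the first favourable time after $k_i$ at which the walk is at distance greater than $\varrho$ from each of $X_{k_1},\dots,X_{k_i}$. These are stopping times. On $\{k_i\le n\}$,
$$\mathsf P[k_{i+1}\le n\mid\mathcal F_{k_i}]\le1-m^{-\gamma}.$$

By the claim, on $\mathcal E_m\cap\{|R_n|\ge m\}$ the set $R_\nu$ is covered by the balls of radius $2\varrho$ around $0$ and around the points $X_{k_i}$ with $k_i\le n$. Hence $k_I\le n$ for $I=\lfloor cm/(\log m)^d\rfloor$. Together with (14), this gives
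$$\mathsf P\big[|R_{m^D}|\ge m\big]\le\mathsf P[\mathcal E_m^c]+(1-m^{-\gamma})^{I-1}\le\exp(-m^c)$$
for all large $m$.

For general $n$, take $m=\lceil n^{1/D}\rceil$. Since $D$ is arbitrary, Theorem 2.3 follows. **QED**

## 7 Appendix

We prove Proposition 2.5. The proof of (4) used only that $w$ is positive, nondecreasing and of polynomial growth. By the Borel–Cantelli lemma, (4) holds almost surely for all large $n$, with $i_0=0$ and $\lambda=(\log n)^2$.

Let $x$ maximize $Z_n$, and put $M=Z_n(x)$, so that $M\ge n/|R_n|$. Let $y$ be an unvisited site adjacent to $R_n$. Then
$$\tau_{0n}(y)=0,\qquad r_0(x,y)\le C|R_n|,\qquad\tau_{0n}(x)\ge c(M-1)M^{-2\alpha}.$$
Taking $\theta=1$ in (4), we obtain
$$\big(n/|R_n|\big)^{1-2\alpha}\le M^{1-2\alpha}\le C|R_n|^2(\log n)^2.$$
This is the required bound. **QED**
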